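# Approach to bound states and exponential photon bounds for massless spin-boson models at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a finite-level atom coupled linearly to a massless Bose field whose correlation function satisfies $\int(1+|t|)^\alpha|h(t)|\,dt<\infty$ with $\alpha\ge1$. For weak coupling and under a Fermi Golden Rule condition, De Roeck and Kupiainen proved relaxation at the rate $t^{-\alpha}$ and a time-independent bound on $\langle e^{\kappa N}\rangle$ for small $\kappa$. We prove this photon bound for every atom and every coupling strength, with no spectral hypothesis. It holds for all $\kappa$ if the ultraviolet cutoff is, for instance, compactly supported or Gaussian. For states of bounded energy and $\alpha\ge2$ we obtain the optimal, Poissonian, dependence on $\kappa$. We also prove that the system approaches its bound states at the rate $t^{1-\alpha}$, and at the rate $t^{-\alpha}$ if there is only one bound state. Both rates and the condition $\alpha\ge1$ are sharp.

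## 1 Model and result

### 1.1 Introduction

An excited atom is expected to emit a few photons and then settle down. De Roeck and Kupiainen [1] proved two quantitative forms of this statement for the spin-boson model, by a cluster expansion around the Markovian weak coupling limit. Their method needs a small coupling constant and an atom whose excited levels decay in second order. We remove both requirements in the range $\alpha\ge1$, which is the range in which [1] gives a time-independent photon bound.

#### 1.1.1 Approach to a stationary state

The first theorem of [1] states that local expectation values converge at the rate $t^{-\alpha}$ to a limit independent of the initial state. The authors observe that this does not obviously follow from spectral information on the Hamiltonian.

Spectral information is available beyond weak coupling. For regular form factors, positive commutator methods give finiteness properties of the point spectrum and number bounds for eigenvectors [8, 9, 10]. We show that, at every coupling, the conclusion of [1], including its rate, holds exactly when the Hamiltonian has a single bound state. If it has several, the system relaxes to a quasi-periodic motion among them, at a rate that we also determine.

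#### 1.1.2 Scattering theory and the photon number

The second theorem of [1] bounds $\langle e^{\kappa N}\rangle$ uniformly in time for small $\kappa$. Together with its refinement [2], it underlies the proofs of asymptotic completeness at weak coupling in [3, 4]. For general Rayleigh scattering, control of the photon number is a hypothesis in [4] and in the recent work of Griesemer and Kußmaul [5]. Gérard's estimate [6] needs no weak coupling, but it grows as a power of time.

To our knowledge, neither a time-independent exponential bound nor a rate of relaxation was known for these models at arbitrary coupling. The bound for all $\kappa$ appears to be new at weak coupling too.

### 1.2 Setup

Let $\mathscr H=\mathscr H_S\otimes\mathscr H_F$, where $\mathscr H_S$ is finite-dimensional and $\mathscr H_F$ is the bosonic Fock space over $\mathfrak h=L^2(\mathbb R^d)$. We write $\Omega$ for the vacuum, $P_\Omega$ for its projection, $N$ for the number operator, and $H_F=d\Gamma(\omega)$ with $\omega(q)=|q|$. Further, $a(f)=\int\overline{f(q)}a_q\,dq$, $\Phi(f)=a(f)+a^*(f)$ and $W(f)=e^{i\Phi(f)}$. The Hamiltonian is
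$$H=H_S+H_F+\lambda D\otimes\Phi(\phi),\tag{1.1}$$
where $H_S$ and $D$ are arbitrary Hermitian matrices, $\lambda\in\mathbb R$ is arbitrary, and $\phi\in\mathfrak h$. Our only standing assumption is the following.

**Assumption A** (Decay of correlations). For some $\alpha\ge1$, the function $h(t)=\langle\phi,e^{-it\omega}\phi\rangle$ satisfies $\int_0^\infty(1+t)^\alpha|h(t)|\,dt<\infty$.

It implies $\phi/\omega\in\mathfrak h$, see (2.2). Hence $H$ is self-adjoint on $\mathrm{Dom}(H_F)$, is bounded below, and has a ground state [7]. Let $\mathscr H_b$ be the closed span of the eigenvectors of $H$, and let $P$ be the projection onto it. We write $\Psi_t=e^{-itH}\Psi$ and $\rho_t=e^{-itH}\rho e^{itH}$.

### 1.3 Initial states and observables

As in [1], we use
$$\Psi_0=\psi_S\otimes W(\psi)\Omega,\quad\|\psi_S\|=1,\qquad O=O_S\otimes W(f),\tag{1.2}$$
and the functions
$$h_\ltimes(t)=\langle\phi,e^{-it\omega}\psi\rangle,\qquad h_\rtimes(t)=\langle\phi,e^{it\omega}f\rangle,\qquad h_\Join(t)=\langle\psi,e^{it\omega}f\rangle .$$
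Let $\mathfrak h_1$ be the space of $f$ with $h_\rtimes\in L^1(\mathbb R_+)$. Let $\mathfrak W$ be the $C^*$-algebra generated by the operators $O_S\otimes W(f)$ with $f\in\mathfrak h_1$. For the rates of convergence we need the regularity assumption of [1].

**Assumption B.** $\int_0^\infty(1+t)^\alpha(|h_\ltimes(t)|+|h_\rtimes(t)|)\,dt<\infty$ and $\sup_{t\ge0}(1+t)^\alpha|h_\Join(t)|<\infty$.

### 1.4 Results

**Theorem 1.1.** *Let Assumption A hold.*

1) *We have $1\le\dim\mathscr H_b<\infty$. For every unit vector $\Psi_0\in\mathscr H$ there is a unique density matrix $\rho^+$ on $\mathscr H_b$ such that, for all $O\in\mathfrak W$,*
$$\Delta(t):=\langle\Psi_t,O\Psi_t\rangle-\mathrm{Tr}[Oe^{-itH}\rho^+e^{itH}]\to0,\qquad t\to\infty .$$

2) *If $\Psi_0$ and $O$ are as in (1.2) and satisfy Assumption B, then $\Delta(t)=\mathcal O(t^{1-\alpha})$.*

3) *If in addition $\dim\mathscr H_b=1$, then $\langle\Psi_t,O\Psi_t\rangle=\langle\Psi_{\rm gs},O\Psi_{\rm gs}\rangle+\mathcal O(t^{-\alpha})$, where $\Psi_{\rm gs}$ is the ground state.*

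The condition $\dim\mathscr H_b=1$ is necessary for a limit independent of $\Psi_0$, since $\mathfrak W$ distinguishes any two orthogonal eigenvectors.

**Theorem 1.2.** *Let Assumption A hold and let $\Psi_0$ be as in (1.2).*

1) *There is $\kappa_0>0$, depending only on $H$, such that, if $h_\ltimes\in L^1(\mathbb R_+)$, then*
$$\sup_{t\ge0}\langle\Psi_t,e^{\kappa N}\Psi_t\rangle<\infty\tag{1.3}$$
*for all $\kappa\le\kappa_0$.*

2) *If $h_\ltimes\in L^1(\mathbb R)$ and $\Psi_0\in\mathrm{Dom}(e^{\beta H})$ for all $\beta>0$, then (1.3) holds for every $\kappa\in\mathbb R$. The domain condition is satisfied if $e^{\beta\omega}\phi,\,e^{\beta\omega}\psi\in\mathfrak h$ for all $\beta>0$.*

3) *Let $h_\ltimes\in L^1(\mathbb R)$, $\chi\in C_c^\infty(\mathbb R)$ and $\Psi=\chi(H)\Psi_0$. Then (1.3) holds for $\Psi$ and every $\kappa\in\mathbb R$. If $\alpha>1$, there is a constant $\breve C$ such that*
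$$\sup_{t\in\mathbb R}\langle\Psi_t,e^{\kappa N}\Psi_t\rangle\le\exp\big(\breve Ce^{\gamma\kappa}\big),\qquad\kappa\ge0,\qquad\gamma=\max\Big(1,\frac1{\alpha-1}\Big).\tag{1.4}$$

The vectors in 3) span a dense subspace that is invariant under the dynamics.

### 1.5 Discussion of the results

#### 1.5.1 Quadratic Hamiltonians

Solvable models show in what sense the theorems are sharp. Take $\mathscr H_S=\mathbb C$, $\lambda D=1$ and $\Psi_0=\Omega$. Then $\Psi_t$ is a coherent state with amplitude $k_t=-i\int_0^te^{-is\omega}\phi\,ds$, so
$$\langle\Psi_t,e^{\kappa N}\Psi_t\rangle=e^{(e^\kappa-1)\|k_t\|^2},\qquad\langle\Psi_t,W(f)\Psi_t\rangle=e^{-\|f\|^2/2+2i\,\mathrm{Re}\langle f,k_t\rangle}.$$
Choose $\phi$ with $h(t)=(1+it)^{-1-r}$. The integral in Assumption A is then finite exactly for $\alpha<r$.

- For $r=1$ we have $\|k_t\|^2=\log(1+t^2)$. So Theorem 1.2 is false for every $\alpha<1$.
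- For $r>1$ and one of the choices $f=\phi$, $f=i\phi$, the deviation $\Delta(t)$ is of exact order $t^{-r}$. So the exponent in Theorem 1.1, 3) is optimal.
- For $H_S=0$, $\lambda D=\sigma_z$ and $\sigma_x\psi_S=\psi_S$, one finds $\langle\Psi_t,\sigma_x\Psi_t\rangle=e^{-2\|k_t\|^2}$. For non-integer $r>1$ this converges at the exact rate $t^{1-r}$. So the exponent in Theorem 1.1, 2) is optimal.
- In the one-level model, time averaging shows that the left side of (1.4) is at least $|\langle\Psi_{\rm gs},\Psi\rangle|^2\exp((e^\kappa-1)\|\phi/\omega\|^2)$. So the value $\gamma=1$, obtained for $\alpha\ge2$, is optimal.

#### 1.5.2 What is not proved

We do not know whether (1.3) holds for all $\kappa$ without any condition on the energy distribution, or whether $\gamma$ is optimal for $1<\alpha<2$. Our constants come from a compactness argument and depend on $\lambda$ in an uncontrolled way. We do not recover the perturbative estimates of [1] or its weak coupling results for $\alpha<1$.

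### 1.6 Plan of the proof

Section 2 derives a *restart formula*. At any time, the state of the field can be replaced by the vacuum, at the price of inserting the operator $D$ at later times. The coefficients of these insertions form a function $F[\rho]$, the memory of the state. Since $h$ has a finite first moment, the memories that occur lie in a precompact subset of an $L^1$-space.

Section 3 shows that, after a fixed long time, every memory is close to that of a bound state. This statement takes the place of the weak coupling limit in [1].

Section 4 iterates it. The small remainder is restarted, and this gives a renewal inequality for the rate of convergence. The same iteration survives the insertion of a weight $\Gamma(1+v)$ when $v$ is small in a suitable norm. That covers small $\kappa$, and arbitrarily large weights on sufficiently soft photons. The other photons are controlled by energy conservation.

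Several ideas come from earlier work. The restart formula is a form of the Feynman–Vernon representation [11], and $F[\rho]$ is an analogue of the hierarchy of Tanimura and Kubo [12]. Bounding correlations of $D$ by unitarity in order to perturb the bath is done, for finite times, in [13]. The role of the first moment is familiar from one-dimensional statistical mechanics [14, 15]. Pull-through formulas, and the fact that bound states are vacua for the asymptotic fields, are standard; see for example [6, 7].

## 2 Restart representation

### 2.1 Notation

We absorb constants into $\phi$, so that $\lambda=1$ and $\|D\|\le1$. Constants $C$ depend only on $H$ and $\alpha$. Constants $\breve C$ may also depend on the initial state and the observable. Put $D(s)=e^{isH}De^{-isH}$ and $f_s=e^{is\omega}f$. Then $f_s\to0$ weakly as $|s|\to\infty$, and $\langle\phi_s,\phi_{s'}\rangle=h(s-s')$. Define
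$$[f]=\int_0^\infty|\langle f_u,\phi\rangle|\,du,\qquad\eta(s)=[\phi_s]=\int_s^\infty|h|,\qquad\mu=\int_0^\infty\eta,$$
$$\delta(T)=\int_{\mathbb R}|h(u)|\min(|u|,u^2/T)\,du.\tag{2.1}$$
Then $\delta(T)\to0$ as $T\to\infty$. For $\alpha>1$ and $T\ge1$ we have $\delta(T)\le CT^{-1/\gamma}$.

Let $\mathfrak d$ be the linear span of the vectors $\phi_s$, $s\in\mathbb R$, and of their orthogonal complement. It is dense in $\mathfrak h$ and contained in $\mathfrak h_1=\{f:[f]<\infty\}$. In particular, $\mathfrak W$ acts irreducibly.

The Fourier transform of $h$ is $C^1$ and vanishes on a half-line ending at $0$. Hence $\int h=\int th=0$, and for $t>0$,
$$\|(e^{it\omega}-1)\phi/\omega\|^2=\int(t-|s|)_+h(s)\,ds=-\int\min(t,|s|)h(s)\,ds\le2\mu .$$
Averaging over $t$ and using Fatou's lemma gives
$$\|\phi/\omega\|^2\le\mu.\tag{2.2}$$

A *weight* is a bounded Borel function $v\ge0$ of $\omega$ such that $h_v(t)=\langle\phi_t,v\phi\rangle$ satisfies
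$$\epsilon_v:=\int_{\mathbb R}(1+|t|)|h_v(t)|\,dt<\infty .$$
For $\mathbf q=(q_1,\dots,q_n)$ put $a_{\mathbf q}=a_{q_1}\cdots a_{q_n}$ and $M_n^v(\Psi)^2=\int\prod_jv(q_j)\,\|a_{\mathbf q}\Psi\|^2d\mathbf q$. We omit the superscript if $v=1$. Then
$$\langle\Psi,\Gamma(1+wv)\Psi\rangle=\sum_{n\ge0}\frac{w^n}{n!}M_n^v(\Psi)^2\tag{2.3}$$
for $w\ge0$, and for all complex $w$ if $\Psi$ belongs to $\mathscr E=\bigcap_\kappa\mathrm{Dom}(e^{\kappa N})$. Let $\mathscr D$ be the span of the operators $|\Psi\rangle\langle\Psi'|$ with $\Psi,\Psi'\in\mathscr E$.

### 2.2 Paths and the pull-through formula

For a collection $X$ of times $0\le s_1\le\dots\le s_m\le t$, define the contraction
$$U_t(X)=e^{-i(t-s_m)H}D\cdots De^{-i(s_2-s_1)H}De^{-is_1H}.$$
Expand in the bounded operator $H_S$, and insert spectral projections of $D$ into the Dyson series. This gives
$$U_t(X)=\int\mathsf m_t(d\tau)\otimes V(\tau)\prod_{s\in X}\tau(s).\tag{2.4}$$
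Here $\tau$ runs over step functions $[0,t]\to\mathrm{spec}\,D$, and $\mathsf m_t$ is a matrix-valued measure of finite total variation. The unitary $V(\tau)$ is the propagator of $H_F+\tau(s)\Phi(\phi)$:
$$V(\tau)=e^{-\int_{0<s'<s<t}\tau(s)\tau(s')h(s-s')}\,e^{-itH_F}e^{a^*(k)}e^{-a(k)},\qquad k=-i\int_0^t\tau(s)\phi_s\,ds.\tag{2.5}$$
It equals $e^{-itH_F}W(-\int_0^t\tau\phi_s\,ds)$ up to a phase. Hence $U_t(X)$ preserves $\mathscr E$. Commuting $a_q$ through $V(\tau)$ gives the pull-through formula
$$a_qU_t(X)\Psi=e^{-it\omega(q)}\Big(U_t(X)a_q\Psi-i\int_0^t\phi_s(q)\,U_t(X\cup\{s\})\Psi\,ds\Big).\tag{2.6}$$
The same formulas hold for negative $t$, with the order of the times reversed.

Apply (2.6) $n$ times. In a term with $l$ time integrals, the squared norm contains $l$ factors bounded by $\iint_{[0,t]^2}|h_v(s-s')|\le|t|\epsilon_v$. Therefore
$$M_n^v(U_t(X)\Psi)\le\sum_{l=0}^n\binom nl(|t|\epsilon_v)^{l/2}M^v_{n-l}(\Psi).\tag{2.7}$$

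### 2.3 The restart formula

A *configuration* $Y$ is a finite collection of points $y=(s_y,\pm)\in[0,\infty)\times\{+,-\}$. We write $\int dY=\sum_n\frac1{n!}\int dy_1\cdots dy_n$, where $\int dy$ includes the sum over the sign. The notation $\int_{[0,t]}dY$ restricts all times to $[0,t]$. If $X^\pm$ are the times in $X$ with sign $\pm$, put
$$\mathcal U_t(X)\rho=U_t(X^+)\,\rho\,U_t(X^-)^*.$$
For a bounded complex function $b$ of $\omega$, define commuting maps on $\mathscr D$ by
$$\mathcal A_b(s,+)\rho=-i\big(a(\phi_s)\rho+\rho a^*(b\phi_s)\big),\qquad\mathcal A_b(s,-)\rho=i\big(a(\bar b\phi_s)\rho+\rho a^*(\phi_s)\big).$$
The *memory* of $\rho$ is the matrix-valued function
$$F_b[\rho](Y)=\mathrm{Tr}_F\Big[\Gamma(b)\prod_{y\in Y}\mathcal A_b(y)\,\rho\Big].$$
We drop the subscript if $b=1$, and we use the norm $\|F\|_\diamond=\int dY\,4^{|Y|}\|F(Y)\|_1$.

**Lemma 2.1.** *Let $B=e^{a^*(f')}\Gamma(b)e^{a(f)}$ with $f,f'\in\mathfrak h$. Let $\rho\in\mathscr D$ and $\rho^{(t)}=e^{a(f_t)}\rho\,e^{a^*(f'_t)}$. Then*
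$$\mathrm{Tr}_F[B\,\mathcal U_t(X)\rho]=\int_{[0,t]}dY\;\mathrm{Tr}_F\Big[B\,\mathcal U_t(X\cup Y)\big(F_b[\rho^{(t)}](Y)\otimes P_\Omega\big)\Big].\tag{2.8}$$

*Proof.* Use (2.4) on both sides of $\rho$, with paths $\tau$ and $\tau'$. Normal ordering gives
$$V(\tau')^*BV(\tau)=\langle\Omega,V(\tau')^*BV(\tau)\Omega\rangle\;e^{a^*(f'_t+bk-k')}\,\Gamma(b)\,e^{a(f_t+\bar bk'-k)}.$$
The partial trace of $\rho$ against the product of the last three factors is
$$\mathrm{Tr}_F\Big[\Gamma(b)\exp\Big(\int_0^t\big(\tau(s)\mathcal A_b(s,+)+\tau'(s)\mathcal A_b(s,-)\big)ds\Big)\rho^{(t)}\Big].$$
Expand the exponential. The series converges absolutely and uniformly in the paths, since $\|F_b[\rho^{(t)}](Y)\|_1\le\breve C^{|Y|+1}\sqrt{|Y|!}$. By (2.4), the factors $\tau(s)$ and $\tau'(s)$ become insertions of $D$. ∎

## 3 From Hamiltonian dynamics to uniform relaxation

### 3.1 Photons in bound states

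**Lemma 3.1.** *For every weight $v$ and every $\Psi\in\mathscr H_b$, we have $M_n^v(\Psi)^2\le\epsilon_v^n\|\Psi\|^2$. In particular, $\mathscr H_b\subset\mathscr E$.*

*Proof.* Let $\Xi,\Xi'$ be vectors of the form (1.2) with $\psi,\psi'\in\mathfrak d$. The functions $\langle\phi_s,v\psi\rangle$ and $\langle\phi_s,v\psi'\rangle$ are integrable on $\mathbb R$. For $T,T'>0$, iteration of (2.6) gives
$$a_{\mathbf q}\Xi_T=\mathcal T\prod_j\Big(i\psi_{-T}(q_j)-i\int_{-T}^0\phi_s(q_j)D(s)\,ds\Big)\Xi_T,$$
$$a_{\mathbf q}\Xi'_{-T'}=\mathcal T\prod_j\Big(i\psi'_{T'}(q_j)+i\int_0^{T'}\phi_s(q_j)D(s)\,ds\Big)\Xi'_{-T'},$$
where $\mathcal T$ moves factors with larger $|s|$ to the right. Define
$$Q_n=(-1)^n\int_{s_j<0<s'_j}\prod_{j=1}^nh_v(s'_j-s_j)\Big(\mathcal T\prod_jD(s'_j)\Big)^*\,\mathcal T\prod_jD(s_j)\,d\mathbf s\,d\mathbf s'.$$
Then $\|Q_n\|\le\big(\int_0^\infty t|h_v(t)|\,dt\big)^n\le\epsilon_v^n$. The two expansions give
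$$\Big|\int\prod_jv(q_j)\langle a_{\mathbf q}\Xi'_{-T'},a_{\mathbf q}\Xi_T\rangle\,d\mathbf q-\langle\Xi'_{-T'},Q_n\Xi_T\rangle\Big|\le(\epsilon_v+r)^n-\epsilon_v^n .$$
Here $r$ is the sum of
$$|\langle\psi'_{T'},v\psi_{-T}\rangle|,\qquad\int_0^\infty|\langle\phi_s,v\psi_{-T}\rangle|\,ds,\qquad\int_{-\infty}^0|\langle\psi'_{T'},v\phi_s\rangle|\,ds,$$
and of the integral of $|h_v(s'-s)|$ over the part of $\{s<0<s'\}$ outside $[-T,0]\times[0,T']$. Thus $r\to0$ as $T,T'\to\infty$.

For $w<0$ with $|w|\|v\|_\infty<1$, the operator $G=\Gamma(1+wv)-\sum_nw^nQ_n/n!$ is bounded. By the polarized form of (2.3), $\langle\Xi'_{-T'},G\,\Xi_T\rangle\to0$. Multiply by $e^{iTE+iT'E'}$, where $E,E'$ are eigenvalues of $H$, and average over $T$ and $T'$. The mean ergodic theorem and the totality of the vectors $\Xi$ give $PGP=0$.

So, for $\Psi\in\mathscr H_b$ and these $w$, we have $\langle\Psi,\Gamma(1+wv)\Psi\rangle=\sum_nw^n\langle\Psi,Q_n\Psi\rangle/n!$. As $w\uparrow0$, the $n$-th derivative of the left side tends to $M_n^v(\Psi)^2$ by monotone convergence. Hence $M_n^v(\Psi)^2=\langle\Psi,Q_n\Psi\rangle$. ∎

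### 3.2 Limit states

**Proposition 3.2.** *We have $1\le\dim\mathscr H_b<\infty$. Let $\Psi\in\mathscr E$ be a unit vector. Every sequence of times tending to $\infty$ has a subsequence $t_n$ such that, for some density matrix $\sigma$ on $\mathscr H_b$,*
$$\langle\Psi_{t_n},O\Psi_{t_n}\rangle\to\mathrm{Tr}[O\sigma]\qquad\text{for all }O\in\mathfrak W .$$

*Proof. Step 1: emission stops.* Put $\Theta(s)=D(s)\Psi$ and $J(\chi)=\int_0^\infty\chi(s)\,\phi_s\otimes\Theta(s)\,ds\in\mathfrak h\otimes\mathscr H$. Write $a\Psi$ for the function $q\mapsto a_q\Psi$. Then (2.6) reads
$$e^{it(\omega+H)}a\Psi_t=a\Psi-iJ(1_{[0,t]}).\tag{3.1}$$
We claim that $y(s):=\int_0^\infty h(s-s')\Theta(s')\,ds'$ tends to $0$ as $s\to\infty$.

Since $\|y(s)\|\le\|h\|_{L^1}\|\Psi\|$, we may assume for this claim that $\Psi\in\mathrm{Dom}(H_F)$. Then $\|\omega^{1/2}a\Psi_t\|^2=\langle\Psi_t,H_F\Psi_t\rangle$ is bounded in $t$. By (3.1), $\omega^{1/2}J(1_{[0,t]})$ has a weak limit point $G$ as $t\to\infty$. The vector $y(s)$ is the partial inner product of $G$ with $\omega^{-1/2}\phi_s$. This partial inner product is a Hilbert–Schmidt map, and $\omega^{-1/2}\phi_s\to0$ weakly. The claim follows.

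For real, bounded, compactly supported $\chi$, write $2\chi(s)\chi(s')=\chi(s)^2+\chi(s')^2-(\chi(s)-\chi(s'))^2$ to obtain
$$\|J(\chi)\|^2\le\int_0^\infty\chi(s)^2\|y(s)\|\,ds+\frac12\iint(\chi(s)-\chi(s'))^2|h(s-s')|\,ds\,ds'.\tag{3.2}$$

*Step 2: photons in finitely many modes.* Let $p$ be a finite-rank orthogonal projection with range in $\mathfrak h_1$. Then $u\mapsto\|p\phi_{-u}\|$ is integrable on $\mathbb R_+$. We claim that, for every $T>0$,
$$\limsup_{t\to\infty}\langle\Psi_t,d\Gamma(p)\Psi_t\rangle^{1/2}\le\int_0^T\|p\phi_{-u}\|\,du+\delta(T)^{1/2}.\tag{3.3}$$
Since $pe^{-it\omega}a\Psi\to0$, it suffices by (3.1) to estimate $\|pe^{-it\omega}J(1_{[0,t]})\|$. Let $\chi_T(s)=(1-(t-s)/T)_+1_{s\le t}$. For $t\ge T'\ge T$, split
$$1_{[0,t]}=\chi_T+(\chi_{T'}-\chi_T)+(1_{[0,t]}-\chi_{T'}).$$
The first piece contributes at most the first term of (3.3).

The second piece has values in $[0,1]$, total variation at most $2$ and Lipschitz constant at most $1/T$. So the second term of (3.2) is at most $\delta(T)$ for this piece. The first term of (3.2) vanishes as $t\to\infty$, by Step 1.

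The third piece contributes at most $\int_0^\infty\|p\phi_{-u}\|\min(1,u/T')\,du$, which vanishes as $T'\to\infty$. This proves (3.3).

*Step 3: limit states are density matrices.* The space $\mathfrak h_1$ is separable in the norm $\|f\|+[f]$. Choose an orthonormal basis of $\mathfrak h$ whose span is a dense subspace of $\mathfrak h_1$ for this norm. Let $p_k$ project on the first $k$ basis vectors, with $p_0=0$. By (3.3), there are finite numbers $\vartheta_k\to0$, independent of $\Psi$, such that
$$\limsup_{t\to\infty}\langle\Psi_t,d\Gamma(p_l-p_k)\Psi_t\rangle\le\vartheta_k,\qquad l>k\ge0.$$
Let $\mathscr K$ be the set of density matrices with $\mathrm{Tr}[\sigma\,d\Gamma(1-p_k)]\le\vartheta_k$ for all $k\ge0$. This set is tight: the finite-rank projection $\Pi=\Gamma(p_k)1_{N\le n}$ satisfies $\mathrm{Tr}[\sigma(1-\Pi)]\le\vartheta_k+\vartheta_0/n$ on $\mathscr K$. By Lemma 3.1, every normalized eigenvector defines an element of $\mathscr K$. Hence $\dim\mathscr H_b<\infty$.

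Restrict the state $\Psi_t$ to the atom and the first $k$ modes. The number operator of these modes has compact resolvent and bounded expectation. Along a subsequence $t_n$, these restrictions therefore converge in trace norm, for every $k$, to consistent density matrices $\sigma^{(k)}$.

Extend $\sigma^{(k)}$ by the vacuum in the remaining modes. In the state $\sigma^{(l)}$, the modes $k+1,\dots,l$ are empty with probability at least $1-\vartheta_k$. Hence $\|\sigma^{(l)}-\sigma^{(k)}\|_1\le2\sqrt{\vartheta_k}+\vartheta_k$, and $\sigma^{(k)}$ converges to some $\sigma\in\mathscr K$.

We now have the asserted convergence for $O=O_S\otimes W(f)$ with $f$ in the span of the basis. By (2.6),
$$\|(W(f)-1)\Psi_t\|\le2\|a(f)\Psi_t\|+\|f\|\le\breve C(\|f\|+[f]),$$
uniformly in $t\ge0$. With the Weyl relations, this extends the convergence to all $f\in\mathfrak h_1$, and hence to $\mathfrak W$.

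*Step 4: limit states are bound.* Let $s\ge0$ and $O=O_S\otimes W(f)$ with $f\in\mathfrak h_1$. By (2.4), $e^{isH}Oe^{-isH}$ is an integral, against a finite measure, of operators of the same form. Dominated convergence shows that $\sigma_s$ is the limit state along $t_n+s$. Thus $\sigma_s\in\mathscr K$ for all $s\ge0$.

By the RAGE theorem, the long-time average of $\mathrm{Tr}[\Pi\sigma_s]$ is at most $\mathrm{Tr}[P\sigma]$ for every finite-rank projection $\Pi$. Tightness now gives $\mathrm{Tr}[P\sigma]=1$. ∎

### 3.3 Histories and their memories

A *seed* is an operator $\sigma$ with $\|\sigma\|_1\le1$ that has either the form $\sigma_S\otimes P_\Omega$ (type 0) or the form $P\sigma P$ (type 1). A *history* of duration $t$ with $m$ insertions is an operator $\rho=\mathcal U_t(X)\sigma$, where $\sigma$ is a seed and $|X|=m$. Histories belong to $\mathscr D$ and have trace norm at most $1$.

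**Lemma 3.3.** *Let $\rho$ be a history of duration $t$ with $m$ insertions, and let $f\in\mathfrak h_1$. Then*
$$a(f)\rho=-i\int_0^\infty\langle f_u,\phi\rangle\,\rho^{u,+}du,\qquad\rho\,a^*(f)=i\int_0^\infty\langle\phi,f_u\rangle\,\rho^{u,-}du,\tag{3.4}$$
*where $\rho^{u,\pm}$ is zero or a history of duration $\max(t,u)$ with $m+1$ insertions. Consequently,*
$$\|F[\rho](Y)\|_1\le\prod_{y\in Y}2\eta(s_y),\qquad\|F[\rho]\|_\diamond\le K:=e^{16\mu}.\tag{3.5}$$
*The memories of all histories form a precompact set for $\|\cdot\|_\diamond$. Finally, for all $\xi\in\mathscr D$ and $t\ge0$,*
$$\|F[\xi_t]\|_\diamond\le K\|F[\xi]\|_\diamond.\tag{3.6}$$

*Proof.* For type 0, (3.4) is (2.6), with the new insertion placed at time $t-u$. For type 1, write $\rho=\mathcal U_{t+T}(X+T)\sigma_{-T}$ and apply (2.6). Then let $T\to\infty$, using $\|a(f_{t+T})P\|\to0$.

Iteration of (3.4) gives (3.5). It also shows that the memories are equicontinuous for each fixed $|Y|$, because $[\phi_s-\phi_{s'}]\le\|h(\cdot+s-s')-h\|_{L^1}$. Precompactness follows from the Arzelà–Ascoli theorem and dominated convergence.

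For (3.6), note that $\exp(\sum_{y\in Y}x_y\mathcal A(y))$ has the form $\xi\mapsto e^{a(f)}\xi e^{a^*(f')}$. Apply (2.8) with $b=1$ and differentiate once in each $x_y$ at zero. This gives
$$F[\xi_t](Y)=\sum_{Y'\subset Y}\int_{[0,t]}dX\;F\Big[\mathcal U_t(X)\big(F[\xi](X\cup(Y'+t))\otimes P_\Omega\big)\Big](Y\setminus Y').$$
Use (3.5) to integrate over $Y\setminus Y'$, which produces the factor $K$. The remaining integral over $X$ and $Y'$ is at most $\|F[\xi]\|_\diamond$. ∎

We record a consequence of (2.8). Let $O=O_S\otimes W(f)$ with $f\in\mathfrak h_1$, and let $\xi$ be a linear combination of histories. Then
$$\mathrm{Tr}[O\xi_t]=\int_{[0,t]}dY\,\mathrm{Tr}\big[O\,\mathcal U_t(Y)(F[\xi](Y)\otimes P_\Omega)\big]+e(t),\qquad|e(t)|\le\breve C[f_t].\tag{3.7}$$
Indeed, here $\xi^{(t)}=e^{ia(f_t)}\xi e^{ia^*(f_t)}$, and for a single history (3.4) gives
$$\|F[\xi^{(t)}-\xi](Y)\|_1\le(e^{2[f_t]}-1)\prod_{y\in Y}2\eta(s_y).$$
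The constant in (3.7) depends on $\xi$ only through the sum of the moduli of its coefficients. Note that $[f_t]=\int_t^\infty|h_\rtimes|\to0$.

### 3.4 Uniform relaxation

We say that a trace class operator $\rho$ *relaxes* if there is $\rho^+=P\rho^+P$ such that $\mathrm{Tr}[O(\rho_t-\rho_t^+)]\to0$ for all $O\in\mathfrak W$. Here $\rho^+_t=(\rho^+)_t$.

Since $\dim\mathscr H_b<\infty$, there are times $t_n\to\infty$ with $e^{-it_nH}P\to P$. Then $\mathrm{Tr}[O\rho^+]=\lim\mathrm{Tr}[O\rho_{t_n}]$. By irreducibility and Kaplansky's density theorem, $\rho^+$ is unique, and $\rho\mapsto\rho^+$ is a linear, positive, trace-preserving contraction in trace norm. The operators that relax therefore form a closed subspace.

**Proposition 3.4.** *Every history relaxes. Moreover, with the supremum taken over all histories,*
$$R_t(Y):=\sup_\rho\|F[\rho_t-\rho^+_t](Y)\|_1\qquad\text{satisfies}\qquad\lim_{t\to\infty}\int dY\,4^{|Y|}R_t(Y)=0 .$$

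*Proof.* A history $\rho$ is a finite linear combination of pure states given by vectors in $\mathscr E$. By Proposition 3.2, there are $t_n\to\infty$ and $\sigma=P\sigma P$ such that $\mathrm{Tr}_F[W(f)\rho_{t_n}]\to\mathrm{Tr}_F[W(f)\sigma]$ for all $f\in\mathfrak h_1$.

For real $x_j$ and $f=\sum_jx_j\phi_{s_j}$ we have
$$e^{\|f\|^2/2}\,\mathrm{Tr}_F[W(f)\rho_t]=\mathrm{Tr}_F\Big[\exp\Big(\sum_jx_j\mathcal A(s_j,-)\Big)\rho_t\Big].$$
By (3.5), the right side is entire in $x$ and locally bounded uniformly in $t$. Vitali's theorem gives convergence of its derivatives. Since $\mathcal A(s,+)=-\mathcal A(s,-)$, this means that $F[\rho_{t_n}](Y)\to F[\sigma](Y)$ for every $Y$. By dominated convergence, $\|F[\rho_{t_n}-\sigma]\|_\diamond\to0$.

Let $\sigma'$ be a limit point of $\sigma_{-t_n}$. Then $\|F[\rho_t-\sigma'_t]\|_\diamond\to0$ along a subsequence, and by (3.6) for all $t\to\infty$. Apply (3.7) to $\xi=\rho_L-\sigma'_L$ and let $L\to\infty$. This shows that $\rho$ relaxes, with $\rho^+=\sigma'$.

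For two histories $\rho,\tilde\rho$, recurrence on $\mathscr H_b$ and (3.6) give
$$\sup_t\|F[\rho^+_t-\tilde\rho^+_t]\|_\diamond=\limsup_{t\to\infty}\|F[\rho_t-\tilde\rho_t]\|_\diamond\le K\|F[\rho-\tilde\rho]\|_\diamond .$$
So the maps $F[\rho]\mapsto F[\rho_t-\rho_t^+]$ are $2K$-Lipschitz. They tend to zero pointwise on a precompact set, and hence uniformly. Equicontinuity in $Y$ then gives $R_t(Y)\to0$ for each $Y$. Since $R_t(Y)\le2\prod_y2\eta(s_y)$, dominated convergence completes the proof. ∎

## 4 Proof of the main results

### 4.1 Proof of Theorem 1.1: Approach to bound states

#### 4.1.1 Convergence

Fix $O=O_S\otimes W(f)$ with $f\in\mathfrak h_1$. Define
$$\nu(t)=\sup_{\rho\text{ history}}|\mathrm{Tr}[O(\rho_t-\rho_t^+)]|\quad(t\ge0),\qquad\nu(t)=\|POP\|\quad(t<0).$$
The function $\nu$ is bounded. It is measurable, being a supremum of continuous functions on $[0,\infty)$.

Let $s_Y$ be the largest time in $Y$, with $s_\emptyset=0$. Suppose that $\xi\in\mathscr D$ has an integrable memory and satisfies the identity in (3.7) with some $e(t)\to0$, for every such $O$. Put $\xi_Y=\mathcal U_{s_Y}(Y)(F[\xi](Y)\otimes P_\Omega)$. This is $\|F[\xi](Y)\|_1$ times a history, and the integrand in (3.7) equals $\mathrm{Tr}[O(\xi_Y)_{t-s_Y}]$. By Proposition 3.4 and dominated convergence, $\xi$ relaxes, with $\xi^+=\int dY\,(\xi_Y^+)_{-s_Y}$. Moreover,
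$$|\mathrm{Tr}[O(\xi_t-\xi_t^+)]|\le|e(t)|+\int dY\,\|F[\xi](Y)\|_1\,\nu(t-s_Y).\tag{4.1}$$

Take $\xi=|\Psi_0\rangle\langle\Psi_0|$, with $\Psi_0$ as in (1.2) and $h_\ltimes\in L^1(\mathbb R_+)$. Since $a(g)\Psi_0=i\langle g,\psi\rangle\Psi_0$, we have
$$\|F[\xi](Y)\|_1\le\prod_{y\in Y}2|h_\ltimes(s_y)|,\qquad\xi^{(t)}=e^{2i\,\mathrm{Im}\,h_\Join(t)}\xi .$$
So (2.8) gives the identity in (3.7) with $|e(t)|\le\breve C|h_\Join(t)|\to0$, and $\xi$ relaxes.

These $\xi$, with $\psi\in\mathfrak d$, span a dense subspace of the trace class, because a bounded operator is determined by its expectations in such coherent states. Hence every trace class operator relaxes. This proves statement 1).

Splitting the integral in (4.1) at $s_Y=t/2$, we also get
$$|\Delta(t)|\le\breve C\Big(|h_\Join(t)|+\sup_{[t/2,t]}\nu+\int_{t/2}^\infty|h_\ltimes|\Big).\tag{4.2}$$
Under Assumption B, the first and last terms are $\mathcal O(t^{-\alpha})$. It remains to bound $\nu$.

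#### 4.1.2 The renewal inequality

Let $\epsilon=4^{-\alpha}/2$, and choose $L\ge1$ with $\int dY\,R_L(Y)\le\epsilon$. Apply (4.1) to $\xi=\rho_L-\rho_L^+$, where $\rho$ is a history. Here $\xi^+=0$. Taking the supremum over $\rho$ gives
$$\nu(t+L)\le\breve C[f_t]+\int\pi(ds)\,\nu(t-s),\qquad t\ge0,\tag{4.3}$$
where $\pi$ is the image of $R_L(Y)\,dY$ under $Y\mapsto s_Y$. This measure has mass at most $\epsilon$. By (3.5), it has a density bounded by $C\eta(s)$ on $(0,\infty)$.

We have $\eta(t)+[f_t]\le\breve C(1+t)^{-\alpha}$ and $\int_t^\infty\eta\le C(1+t)^{1-\alpha}$. Splitting (4.3) at $s=t/2$ gives
$$\nu(t+L)\le\breve C(1+t)^{-r}+\epsilon\sup_{[t/2,t]}\nu\tag{4.4}$$
with $r=\alpha-1$. For $t\ge L$ we have $1+t+L\le4(1+t/2)$. Hence $S(T)=\sup_{0\le t\le T}(1+t)^r\nu(t)$ satisfies $S(T)\le\breve C+4^r\epsilon S(T)$. Since $4^r\epsilon\le1/2$, $S$ is bounded. With (4.2), this proves statement 2).

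If $\dim\mathscr H_b=1$, repeat the argument with $O-\langle\Psi_{\rm gs},O\Psi_{\rm gs}\rangle$ in place of $O$. Then $\nu(t)=0$ for $t<0$. Integrating (4.3) and using $\int_0^\infty[f_t]\,dt<\infty$ gives $\int_0^T\nu\le\breve C+\epsilon\int_0^T\nu$. So $\nu$ is integrable.

The region $s>t/2$ in (4.3) now contributes at most $C\eta(t/2)\|\nu\|_{L^1}$. Thus (4.4) holds with $r=\alpha$, and statement 3) follows as before. ∎

### 4.2 Photon number bound

#### 4.2.1 Small weights

**Proposition 4.1.** *There is $\epsilon_0>0$, depending only on $H$, such that for every weight with $\epsilon_v\le\epsilon_0$ and every history $\rho$ with $m$ insertions,*
$$\|\mathrm{Tr}_F[\Gamma(1+v)\rho]\|_1\le3\cdot4^m .$$

No smallness of $\|v\|_\infty$ is required.

*Proof. Step 1: a finite quantity.* We use a continuity argument, and first arrange that the quantity to be bounded is finite. Fix an integer $n_0$ and a number $\zeta\in(0,1/2]$ with $\zeta\|v\|_\infty\le1$. For $\theta\in[0,1+\zeta]$ and $z\in\mathbb C$, put
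$$w=-\zeta+\theta z,\qquad b=1+wv,\qquad Z(\rho)=\mathrm{Tr}_F[\Gamma(b)\rho].$$
For $\rho\in\mathscr D$, $Z(\rho)$ is entire in $z$. For a matrix-valued or scalar series $G=\sum_nG_nz^n$, set $\|G\|_\bullet=\sum_{n\le n_0}\|G_n\|_1$. This seminorm is submultiplicative, and $\|w\|_\bullet\le2$. In this proof, $\|\cdot\|_\diamond$ is formed with $\|\cdot\|_\bullet$ in place of the trace norm.

For $i=0,1$, let $A_i(\theta)$ be the supremum of $4^{-m}\|Z(\rho)\|_\bullet$ over all $m$ and all histories of type $i$ with $m$ insertions. Let $A=\max(A_0,A_1)$.

If $|w+\zeta|\le\zeta$, then $|b|\le1$ and $\Gamma(b)$ is a contraction. By Cauchy's estimate, the $n$-th coefficient of $Z(\rho)$ is $\theta^n$ times a matrix of trace norm at most $\zeta^{-n}$. Hence $A$ is finite and continuous in $\theta$, and $A(0)\le1$.

We shall show that $A(\theta)\ne3$ for all $\theta$, with $\epsilon_0$ independent of $\zeta$ and $n_0$. Then $A(1+\zeta)<3$. Letting $n_0\to\infty$ and setting $z=1$ proves the proposition.

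*Step 2: two estimates.* The restart formula (2.8), with $f=f'=0$, gives
$$\|Z(\mathcal U_t(X)\xi)\|_\bullet\le4^{|X|}A\,\|F_b[\xi]\|_\diamond,\qquad\xi\in\mathscr D.\tag{4.5}$$
By its singular value decomposition, a seed is a convex combination of operators $|\Psi\rangle\langle\Psi'|$ with $M_n^v(\Psi),M_n^v(\Psi')\le\epsilon_v^{n/2}$. For type 1 this is Lemma 3.1. By (2.7) and (2.3), every history of duration at most $T$ therefore satisfies
$$\|Z(\rho)-\mathrm{Tr}_F\rho\|_\bullet\le e^{4(1+T)\epsilon_v}-1.\tag{4.6}$$

*Step 3: comparison of memories.* Let $c=1/100$. Choose $k\ge1$ with $4^{-k}K\le c$. By Proposition 3.4, choose $L$ such that $\|F[\rho_L-\rho_L^+]\|_\diamond\le c$ for all histories. We claim that, if $\epsilon_0$ is small enough, then
$$\|F_b[\rho]-F[\rho]\|_\diamond\le c(1+A)\tag{4.7}$$
for all histories of duration at most $kL$ with at most $k$ insertions.

Apply (3.4) to each factor $\mathcal A_b(y)$. This produces an integral over a variable $u$, with a kernel made of two parts. The first part is the kernel for $b=1$, of total modulus $2|h(s_y+u)|$. The second is proportional to $w$ and has seminorm at most $2|h_v(s_y+u)|$. The integrand is $Z(\rho')$, where $\rho'$ is zero or a history with at most $k+|Y|$ insertions. The function $F[\rho]$ has the same expansion, with only the first part of the kernel and with $\mathrm{Tr}_F\rho'$ as integrand.

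Fix $T\ge kL$. Each point of $Y$ carries a factor $4$ from the norm, a factor $2$ from the sum over signs and, where we use $A$, another factor $4$. The contributions to the left side of (4.7) are bounded as follows.

- Terms containing at least one kernel $h_v$ give at most $4^kA\,e^{64\mu}(e^{64\epsilon_v}-1)$.
- Terms without $h_v$ in which some $u$ exceeds $T$ give at most $(4^kA+1)\,e^{64\mu}\cdot64\int_T^\infty\eta$.
- In the remaining terms $\rho'$ has duration at most $T$. By (4.6), they give at most $K(e^{4(1+T)\epsilon_v}-1)$.

Choosing first $T$ large and then $\epsilon_0$ small proves (4.7). We also arrange that the right side of (4.6) is at most $1$ for this $T$.

*Step 4: stopping.* Let $\rho$ be a history with $m$ insertions. If it has type 1, absorb the initial evolution into the seed. Then either $\rho$ is a seed or its first insertion occurs at time $0$.

Follow the history from time $0$, and stop as soon as one of the following happens:

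(i) the history ends;

(ii) $k$ insertions have been made;

(iii) a time $L$ has passed without an insertion.

This happens no later than time $kL$. Write $\rho=\mathcal U_{t'}(X')\rho'$, where the stopped history $\rho'$ has $j\le k$ insertions and $|X'|=m-j$. Put $A'=cA(3+2A)$.

In case (i), (4.6) gives $\|Z(\rho)\|_\bullet\le2$.

In case (ii), the bounds (4.5), (4.7) and (3.5) give
$$4^{-m}\|Z(\rho)\|_\bullet\le4^{-k}A\,(K+c(1+A))\le A'.$$

In case (iii), the choice of $L$ provides a seed $\sigma$ of type 1 with $\|F[\rho'-\sigma]\|_\diamond\le c$. Applying (4.7) to both $\rho'$ and $\sigma$ gives $\|F_b[\rho'-\sigma]\|_\diamond\le c(3+2A)$. Now write $\rho'=\sigma+(\rho'-\sigma)$. Use the definition of $A_1$ for the first term and (4.5) for the second:
$$4^{-m}\|Z(\rho)\|_\bullet\le4^{-j}A_1+A'.$$
For histories of type 1 we have $j\ge1$ in this case.

Altogether,
$$A_1\le\max(2,A_1/4+A'),\qquad A_0\le\max(2,A_1+A').$$
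Hence $A\le2+3A'=2+3cA(3+2A)$. For $A=3$ the right side equals $2.81$, so $A\ne3$. ∎

Apply (2.8) with $b=1+v$ to a coherent state (1.2), and use Proposition 4.1. For $\epsilon_v\le\epsilon_0$ we obtain
$$\sup_{t\ge0}\langle\Psi_t,\Gamma(1+v)\Psi_t\rangle\le3\exp\Big(\langle\psi,v\psi\rangle+8\int_0^\infty\big(2|h_\ltimes(s)|+|\langle\phi_s,v\psi\rangle|\big)ds\Big).\tag{4.8}$$
The constant weight $v=e^{\kappa_0}-1$, with $\kappa_0$ small, gives **statement 1) of Theorem 1.2**.

#### 4.2.2 Soft photons

**Lemma 4.2.** *There is a constant $C_1$ with the following property. Let $\Psi_0$ be as in (1.2), with $h_\ltimes\in L^1(\mathbb R)$. If $x>0$ and $\beta\ge1$ satisfy $C_1x\,\delta(\beta)\le\epsilon_0$, then*
$$\sup_{t\in\mathbb R}\langle\Psi_t,\Gamma(1+xe^{-\beta\omega})\Psi_t\rangle\le\breve Ce^{\breve Cx},$$
*where $\breve C$ is independent of $x$ and $\beta$.*

*Proof.* Choose a Schwartz function $g$ with $\int g(s)e^{is\omega}ds=e^{-\omega}$ for $\omega\ge0$, and let $g_\beta=\beta^{-1}g(\cdot/\beta)$. For $v=xe^{-\beta\omega}$ we have $h_v=x\,g_\beta*h$ and $\langle\phi_s,v\psi\rangle=x(g_\beta*h_\ltimes)(s)$. Since $\int h=\int th=0$,
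$$h_v(t)=x\int h(s)\big(g_\beta(t-s)-g_\beta(t)+sg_\beta'(t)\big)ds .$$
By scaling and Taylor's formula, the expression in brackets has norm at most $C_1\min(|s|,s^2/\beta)$ in $L^1((1+|t|)dt)$. Hence $\epsilon_v\le C_1x\delta(\beta)$, and (4.8) gives the bound for $t\ge0$.

Complex conjugation turns the backward evolution into the forward evolution of the model with data $\bar H_S,\bar D,\bar\phi$. That model has the same $h$, and the new $h_\ltimes$ is again integrable on $\mathbb R$. Taking the smaller of the two values of $\epsilon_0$ covers $t<0$. ∎

#### 4.2.3 Hard photons

From now on we add a constant to $H_S$ so that $H\ge0$.

**Lemma 4.3.** *Let $\Psi$ have spectral support in $[0,E]$, with $E\ge1$. Suppose that each $M_n(\Psi_t)$ is polynomially bounded in $t$. Then, for all $x,\beta>0$,*
$$\sup_{t\in\mathbb R}\langle\Psi_t,(1+x)^N\Psi_t\rangle\le2e^{8\mu x+C\beta E}\,\sup_{t\in\mathbb R}\langle\Psi_t,\Gamma(1+4xe^{-\beta\omega})\Psi_t\rangle .$$

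*Proof.* Choose a Schwartz function $g$ such that $H\Psi=\int g(s)\Psi_s\,ds$ and $\Lambda:=2\|g\|_{L^1}\le CE$. Write $|\mathbf q|=\sum_j\omega(q_j)$ and $G_{\mathbf q}(t)=\|a_{\mathbf q}\Psi_t\|$. For almost every $\mathbf q$, the stationary pull-through formula gives
$$(H+|\mathbf q|)a_{\mathbf q}\Psi_t=a_{\mathbf q}H\Psi_t-\sum_j\phi(q_j)D\,a_{\mathbf q\setminus q_j}\Psi_t .$$
Let $(\mathcal SG)(t)=\Lambda^{-1}\int|g(s)|G(t+s)\,ds$. For $|\mathbf q|>\Lambda$, positivity of $H$ implies
$$G_{\mathbf q}\le\mathcal SG_{\mathbf q}+|\mathbf q|^{-1}\sum_j|\phi(q_j)|\,G_{\mathbf q\setminus q_j}.$$
The operator $2\mathcal S$ averages over time translations, with a law that has all moments. By the polynomial bound, $(\mathcal S^lG_{\mathbf q})(t)\to0$ in $L^2(d\mathbf q)$ as $l\to\infty$. Iterating, and writing $\tilde{\mathcal S}=\frac12\sum_{l\ge0}\mathcal S^l$, we get
$$G_{\mathbf q}\le\sum_j\frac{\omega(q_j)}{|\mathbf q|}\cdot\frac{2|\phi(q_j)|}{\omega(q_j)}\,\tilde{\mathcal S}G_{\mathbf q\setminus q_j},\qquad|\mathbf q|>\Lambda .$$
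The numbers $\omega(q_j)/|\mathbf q|$ sum to one. Induction on $n$ therefore gives, for almost every $\mathbf q$,
$$G_{\mathbf q}\le\sum_{I\subset\{1,\dots,n\}}1_{|\mathbf q_I|\le\Lambda}\prod_{j\notin I}\frac{2|\phi(q_j)|}{\omega(q_j)}\;\tilde{\mathcal S}^{\,n-|I|}G_{\mathbf q_I}.$$
The operator $\tilde{\mathcal S}$ is again an average of time translations. By Minkowski's inequality and (2.2),
$$M_n(\Psi_t)\le\sum_l\binom nl(2\sqrt\mu)^{n-l}\tilde M_l,\qquad\tilde M_l^2:=\sup_t\int_{|\mathbf q|\le\Lambda}\|a_{q_1}\cdots a_{q_l}\Psi_t\|^2d\mathbf q .$$
Let $S$ be the supremum on the right side of the lemma. Since $1_{|\mathbf q|\le\Lambda}\le e^{\beta\Lambda}\prod_je^{-\beta\omega(q_j)}$, (2.3) gives $\tilde M_l^2\le e^{\beta\Lambda}\,l!\,(4x)^{-l}S$. By the Cauchy–Schwarz inequality,
$$\sum_n\frac{x^n}{n!}M_n(\Psi_t)^2\le\sum_n\frac{(2x)^n}{n!}\sum_l\binom nl(4\mu)^{n-l}\tilde M_l^2=e^{8\mu x}\sum_l\frac{(2x)^l}{l!}\tilde M_l^2\le2e^{8\mu x+\beta\Lambda}S .\qquad∎$$

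#### 4.2.4 Proof of Theorem 1.2, statements 2) and 3)

It suffices to treat $\kappa>0$. Put $x=e^\kappa-1$.

The vector $\Psi=\chi(H)\Psi_0$ equals $\int\hat\chi(s)e^{-isH}\Psi_0\,ds$ for a Schwartz function $\hat\chi$. By (2.7), it satisfies the hypotheses of Lemma 4.3. By Minkowski's inequality, it satisfies the bound of Lemma 4.2 with an extra factor $\|\hat\chi\|_{L^1}^2$.

Since $\delta(\beta)\to0$, we can choose $\beta\ge1$ with $4C_1x\delta(\beta)\le\epsilon_0$. The two lemmas give
$$\sup_{t\in\mathbb R}\langle\Psi_t,e^{\kappa N}\Psi_t\rangle\le\breve Ce^{\breve C(x+\beta)}.$$
If $\alpha>1$, we may take $\beta\le C(1+x)^\gamma$. This proves statement 3).

For statement 2), choose $\chi\in C_c^\infty((-1,1))$ with $\sum_{j\ge0}\chi(\cdot-j)=1$ on $[0,\infty)$, and put $\Psi^j=\chi(H-j)\Psi_0$. Let $x'=8x+16x^2$, and choose $\beta\ge1$ with $C_1x'\delta(\beta)\le\epsilon_0$. For $v=4xe^{-\beta\omega}$ we have $(1+v)^2\le1+x'e^{-\beta\omega}$. Lemma 4.2 therefore gives
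$$\langle\Psi^j_t,\Gamma(1+v)\Psi^j_t\rangle\le\|\Psi^j\|\,\|\Gamma(1+v)\Psi^j_t\|\le\breve C_\kappa\|\Psi^j\| .$$
The constant does not depend on $j$, because translating $\chi$ leaves $\|\hat\chi\|_{L^1}$ unchanged. By Lemma 4.3,
$$\sup_t\|e^{\kappa N/2}\Psi_t^j\|\le\breve C_\kappa\,e^{C\beta(j+1)}\|\Psi^j\|^{1/2}.$$
By hypothesis, $\|\Psi^j\|$ decays faster than any exponential in $j$. Summing over $j$ proves (1.3). The sufficient condition for the hypothesis is verified in Appendix A. ∎

## Appendix A. Ultraviolet regularity

Suppose that $e^{\beta\omega}\phi$ and $e^{\beta\omega}\psi$ belong to $\mathfrak h$ for all $\beta>0$. We show that the vector (1.2) lies in $\mathrm{Dom}(e^{\beta H})$ for all $\beta$. By (2.5),
$$V(\tau)W(\psi)\Omega=\exp\Big(-\tfrac12\|\psi\|^2-\int_{0<s'<s<t}\tau(s)\tau(s')h(s-s')+\int_0^t\tau h_\ltimes\Big)\,e^{a^*(e^{-it\omega}(i\psi+k))}\Omega .$$
Rescale the paths to the interval $[0,1]$. For a fixed rescaled path, this vector is an entire function of $t$. It is bounded on compact sets of $t$, uniformly in the path.

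The part of $\mathsf m_t$ of order $n$ in $H_S$ becomes $t^n$ times a fixed measure of total variation at most $C^{n+1}/n!$. Thus $t\mapsto e^{-itH}\Psi_0$ extends to an entire function. By the spectral theorem, $\Psi_0\in\mathrm{Dom}(e^{\beta H})$ for all $\beta$.
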